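\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zp}{\Z/p\Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\seq}{\subseteq}
\newcommand{\stm}{\setminus}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}

\title[The $3k-4$ theorem up to density $1/4$]{Freiman's $3k-4$ theorem in groups of prime order, up to density $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Freiman's $3k-4$ theorem holds, with no loss in the doubling or in
the conclusion, for all subsets of density at most $1/4-\eps$ in a group of
large prime order. The constant $1/4$ is best possible. In the same range of
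densities, every set of doubling at most $3+\eta(\eps)$ is Freiman isomorphic to a
set of integers.
\end{abstract}

\maketitle

\section{Introduction}

For a subset $A$ of an abelian group write $2A:=A+A$ and
$d\ast A:=\{da\colon a\in A\}$. By Freiman's $3k-4$ theorem, a set of $k$
integers with $|2A|=2k+r\le3k-4$ lies in an arithmetic progression with
$k+r+1$ terms. The same is conjectured for $A\seq\Zp$, with $p$ prime, as long
as $2A\ne\Zp$ and $|2A|\le p-r-4$; see \cite[Conjecture 1.2]{CGG}. This question
underlies the structure theory of large sum-free sets. Deshouillers and Lev
\cite{DL} proved that a sum-free subset of $\Zp$ of size $n>0.318p$ lies in a
dilate of $[n,p-n]$ when $p$ is large, and the improvement to $0.313$ in \cite{CGG} comes
from progress on the conjecture.

The known cases trade doubling against density. Freiman treated
$|2A|\le2.4k-3$ for $k<p/35$, and Lev and Serra \cite{LS} reached
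$|2A|<2.7652k-3$ for $10\le k<1.25\cdot10^{-6}p$. At high density the admissible
doubling is $2.136$ \cite{CGG}, and under the conjectured density restriction
it is $2.01$ \cite{G24}, improving \cite{SZ}. The full bound $3k-4$ was obtained
by Green and Ruzsa \cite{GR06} for $k<10^{-215}p$.

Our main result goes past the doubling $3$, at all densities allowed by the
conjecture up to an arbitrarily small error.

\begin{theorem}\label{t:main}
For every $\eps>0$ there exist $\eta>0$ and $p_0$ with the following property.
Let $p>p_0$ be prime, and let $A\seq\Zp$ be a set of size $k\ge1$ with
$2A\ne\Zp$ and
$$ |2A|=2k+r\le\min\{(3+\eta)k,\ (1-\eps)p-r\}. $$
Then one of the following holds:
\begin{itemize}
\item[(a)] $A$ lies in an arithmetic progression with at most $(p+1)/2$ terms;
\item[(b)] $A\seq I_1\cup I_2$, where $I_1$ and $I_2$ are arithmetic
progressions with the same difference, both meeting $A$, and the sets
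$2I_1,\ I_1+I_2,\ 2I_2$ are pairwise disjoint.
\end{itemize}
\end{theorem}

In either case $A$ is Freiman isomorphic to a set of integers, so inverse
theorems for the integers apply to it. In particular, we get

\begin{theorem}\label{t:3k}
Let $\eps>0$, and let $p$ be a sufficiently large prime. Suppose that
$A\seq\Zp$ has size $k\ge1$, that $2A\ne\Zp$, and that
$$ |2A|=2k+r\le\min\{3k-4,\ (1-\eps)p-r\}. $$
Then $A$ lies in an arithmetic progression with $k+r+1$ terms, and $2A$ contains
an arithmetic progression with the same difference and $2k-1$ terms. This
applies, in particular, whenever $|2A|\le3k-4$ and $k\le(1-\eps)p/4$.
\end{theorem}

The constant $1/4$ cannot be increased. If $p=4r+11$ and $r\ge2$, then the set
$[0,r+1]\cup\{r+3,2r+6\}$ has $k=(p+5)/4$ elements and $3k-4$ sums, but violates
the conclusion (see \cite{CSS} and \cite[Example 6]{G24}).

\begin{corollary}
Let $\eps>0$, and let $p$ be a sufficiently large prime. Every sum-free set
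$A\seq\Zp$ of size $n\ge(1/4+\eps)p$ lies in a dilate of $[n,p-n]\pmod p$.
\end{corollary}

We do not settle the conjecture in full: small primes and the range
$r+4\le p-|2A|<r+\eps p$ are not covered. We also give no explicit values for
$\eta$ and $p_0$.

The heart of the proof is algebraic. The set $A$ spans a space of functions on the roots
of $t^p-1$, and the square of this space has dimension $|2A|$. After a small
modification of $A$, we deform the roots into those of $t^p-zt-1$, whose Galois group
is the full symmetric group. We then show that the quadrics through the resulting
points have a common tangent vector, which yields a non-constant Freiman
homomorphism to $\Z$. The statement on quadrics is an infinitesimal relative of the
Eisenbud--Harris conjecture in Castelnuovo theory \cite{EGH}. Its proof borrows
Castelnuovo's pencils and ideas from Petri's analysis of canonical curves (see
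\cite{ACGH}), Petrakiev's symmetric position \cite{Pk}, and Petridis's proof of
Pl\"unnecke's inequality \cite{Pt}. For the analogy between small sumsets and small
squares of linear codes, see \cite{CTZ}.

\section{Some lemmas}\label{s:lemmas}

We abbreviate ``arithmetic progression'' to ``progression'', and call a union of
two progressions with the same difference a \emph{bi-progression}. The first
three lemmas are known.

\begin{lemma}[\cite{GR06}]\label{l:GR}
There is $c>0$ such that every $A\seq\Zp$ with $|A|\le cp$ and $|2A|\le4|A|$ lies
in a progression with at most $(p+1)/2$ terms.
\end{lemma}

\begin{lemma}\label{l:Z}
Let $B$ be a set of $k\ge1$ integers, and let $d:=\gcd(B-B)$.
\begin{itemize}
\item[(a)] {\rm(\cite[Theorem 7.1]{G13})} If $D\in\{2B,B-B\}$ and
$|D|=2k+r\le3k-4$, then $B$ lies in a progression with $k+r+1$ terms and $D$
contains a progression with $2k-1$ terms, both of difference $d$.
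\item[(b)] {\rm(\cite{J})} There is $c>0$ such that if $k$ is large and
$|2B|=3k-3+b$ with $0\le b\le ck$, then $B$ lies in a progression with at most
$2k-1+2b$ terms or in a bi-progression with at most $k+b$ terms.
\end{itemize}
\end{lemma}

\begin{lemma}[\cite{G24}]\label{l:G}
Let $X,Y\seq\Zp$ be non-empty, with $|X|\ge|Y|$ and $X+Y\ne\Zp$. If
$|X+Y|=|X|+|Y|+r\le\min\{|X|+1.01|Y|-3,\ p-r-3\}$, then $X$ and $Y$ lie in
progressions with the same difference and at most $|X|+r+1$ and $|Y|+r+1$ terms,
respectively.
\end{lemma}

From now on $p$ runs through a sequence of primes tending to infinity, and we pass
to subsequences without mention. In the next two lemmas $A\seq\Zp$ has size $k$,
with $2A\ne\Zp$ and $|2A|=2k+r$, and we assume that for a fixed $\eps>0$
\begin{equation}\label{e:hyp}
  p=O(k),\qquad r\le k+o(p),\qquad 2k+2r\le(1-\eps)p.
\end{equation}
We say that a set has \emph{type I} if it lies in a progression with $k+r+o(p)$
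terms. It has \emph{type II} if $r=k+o(p)$ and it lies in a bi-progression with
$k+o(p)$ terms. The set $A$ is \emph{almost a bi-progression} if it differs from one
in $o(p)$ elements.

\begin{lemma}\label{l:graph}
Let $X\seq A$ and $|X|=k-o(p)$. If a non-constant map $X\to\Z$ has graph
$\widetilde X\seq\Zp\times\Z$ with $|2\widetilde X|\le|2A|+o(p)$, then $X$ has
type I or II.
\end{lemma}

\begin{proof}
A set of bounded doubling in an abelian group lies in a $2$-proper coset
progression of bounded rank and comparable size \cite{GR07,TV}. We apply this to
$\widetilde X$. If the subgroup of the coset progression is trivial, then $X$ is
the image, under an affine map, of a set $B\seq\Z^d$ with $|B|=|X|$ and
$|2B|=|2\widetilde X|$. Lemma~\ref{l:Z}, which passes to $\Z^d$ by a generic
projection, gives the result.

Otherwise the subgroup is $\Zp$, and the map takes a bounded number $s\ge2$ of values.
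Let $X_1,\dots,X_s$ be its level sets in increasing order of the values, and put
$n_i:=|X_i|$. For a given $i$, consider the pairs
$$ (1,1),\dots,(1,i),(2,i),\dots,(s,i),(s,i+1),\dots,(s,s). $$
They give disjoint parts of $2\widetilde X$, so the Cauchy--Davenport inequality yields
\begin{equation}\label{e:rows}
  (s-1)n_i+(i-1)n_1+(s-i)n_s\le r+o(p)\le k+o(p).
\end{equation}
Suppose that $s\ge3$ and, by symmetry, that $n_1\ge n_s$. If $n_i$ is the largest of
$n_2,\dots,n_s$, then the left side of \eqref{e:rows} is at least $|X|+n_i$. Hence
$n_i=o(p)$ and $n_1=k-o(p)$, which contradicts \eqref{e:rows} with $i=1$.

Thus $s=2$, and we may assume $n_1\ge n_2$. It follows that $r=k+o(p)$, and that
$|2X_1|=2n_1+o(p)$ and $|X_1+X_2|=n_1+n_2+o(p)$. If $p=O(n_2)$, then $X$ has type II by
Lemma~\ref{l:G}. If $n_2=o(p)$, then that lemma puts $X_1$ in a progression with
$n_1+o(p)$ terms. The translates of $X_1$ by the elements of $X_2$ almost coincide, so
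$X_2$ lies in a progression with the same difference and $o(p)$ terms.
\end{proof}

\begin{lemma}\label{l:smooth}
There exist $y\ne0$, $A'\seq A$, and $D\seq2A$ such that $A\stm A'$,
$2A'\stm D$, and $(D+y)\stm D$ have size $o(p)$, and $2A'$ contains two elements differing
by $y$. If $A$ is almost a bi-progression, then also $|(A+y)\stm A|=o(p)$.
\end{lemma}

\begin{proof}
Let $\lambda\to0$ slowly, and let $\widehat A$ be the Fourier transform of $1_A$. There are
at most $\lambda^{-2}$ residues $\xi$ with $|\widehat A(\xi)|\ge\lambda p$. By Dirichlet's
principle there is $y\ne0$ with $\|\xi y/p\|\le\lambda$ for all of them. For $f:=1_A*1_A$,
Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:f}
  \textstyle\sum_s|f(s+y)-f(s)|=O(\lambda p^2).
\end{equation}
By averaging, there is $0<\theta\le\sqrt\lambda\,p$ such that $D:=\{s\colon f(s)>\theta\}$
satisfies $|(D+y)\stm D|=o(p)$. Only $o(p^2)$ pairs from $A$ have their sum outside $D$. By
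Green's removal lemma \cite{Gr}, all such sums disappear after deleting $o(p)$ elements from
$A$ and from the complement of $D$. This gives $A'$.

The sum in \eqref{e:f} is still $o(p^2)$ when $A$ is replaced by $A'$, so $2A'$ meets $2A'+y$.
Finally, if $A$ is almost a bi-progression, then the remaining residues $\xi$ contribute
$o(p^2)$ to $\sum|\widehat A(\xi)|^2$, and the last assertion follows from Parseval's identity.
\end{proof}

The last lemma is a linear form of Petridis's argument \cite{Pt}.

\begin{lemma}\label{l:Pet}
Let $N_0,N_1,N_2,E$ be finite-dimensional vector spaces, with bilinear actions
$E\times N_0\to N_1$ and $E\times N_1\to N_2$ such that $a\cdot b\cdot x=b\cdot a\cdot x$.
Let $\theta>0$, and suppose that the subspace $X\seq N_0$ minimizes
$\dim(E\cdot X)-\theta\dim X$. Then
$$ \dim(E\cdot E\cdot X)\le\theta\dim(E\cdot X),\qquad \theta\codim X\le\dim N_1. $$
If $\theta\le1$, then every linear combination $\kappa\colon N_0\to N_2$ of products of two
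elements of $E$ has rank at most $\dim N_1-(1-\theta)\dim(E\cdot X)$.
\end{lemma}

\begin{proof}
Take a basis $(a_i)$ of $E$, and let
$X_i:=\{x\in X\colon a_i\cdot x\in\sum_{j<i}a_j\cdot X\}$. Then
$\dim(E\cdot X)=\sum_i\dim X/X_i$. Also
$a_i\cdot E\cdot X_i\seq\sum_{j<i}a_j\cdot E\cdot X$, so by minimality
$$ \dim(E\cdot E\cdot X)\le\sum_i\dim(E\cdot X/E\cdot X_i)\le\theta\sum_i\dim X/X_i. $$
Comparing $X$ with $N_0$, we get $\theta\codim X\le\dim N_1-\dim(E\cdot X)$. For $\theta=1$
these estimates show that $\kappa$ has rank at most $\dim N_1$. For $\theta<1$, apply this
last bound to the spaces $N_0/X$, $N_1/E\cdot X$, $N_2/E\cdot E\cdot X$, and add
$\dim(E\cdot E\cdot X)$.
\end{proof}

\section{Spaces of functions with a small square}\label{s:alg}

Let $\Gamma$ be a set of size $p$, and let $K$ be an infinite field on which $\Sym(\Gamma)$
acts by automorphisms. This group acts on the algebra $R:=K^\Gamma$ by
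$(\sigma f)(\sigma P)=\sigma(f(P))$. For subspaces $X,Y\seq R$ we denote by $XY$ the span
of the pointwise products. For $Z\seq\Gamma$, the subspace of those functions in $X$ that
vanish on $Z$ is denoted by $X(-Z)$. We write $\la f\ra:=\sum_{P\in\Gamma}f(P)$.

\begin{proposition}
Let $V\seq R$ be a $\Sym(\Gamma)$-invariant subspace of dimension $k\le p/2$, and let
$S:=V^2$ have dimension $2k+r$. If \eqref{e:hyp} holds and $p$ is large, then
$V(-P)^2\ne S(-P)$ for every $P\in\Gamma$.
\end{proposition}

Throughout this section we assume the contrary, so that by symmetry
\begin{equation}\label{e:notan}
  V(-P)^2=S(-P)\quad\text{for all }P\in\Gamma.
\end{equation}

We use symmetry in the following way. If $\Sym(Z)$ permutes, up to scalars, a family of vectors indexed by
$Z$, then the rank of a subfamily depends only on its size. It therefore equals the smaller of this
size and the total rank. In particular, an invariant subspace of $K^Z$ of dimension $n$
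projects onto any $n$ coordinates. This applies to $V$, to $S$, and to
$$ C:=\{c\in R\colon\la cS\ra=0\}. $$
We have $r\ge-1$ and $\gamma:=\dim C\ge r+\eps p$.

Only countably many sequences of dimensions will occur, and we assume that each of them converges
after division by $p$. A quantity is \emph{large} if this limit is positive. The
index $l$ below does not depend on $p$.

Fix $k$ points of $\Gamma$, and let $I$ consist of $k-2$ of them. For $P\in I$, let $a_P\in V$
equal $1$ at $P$ and vanish at the other $k-1$ points. For $J\seq I$, let $V_J$ be the span of the
$a_P$ with $P\in J$. Choose a chain $I=Z_0\supset Z_1\supset\dotsb$ with $|Z_l|=k-2-l$, and put
$$ U_l:=V(-Z_l),\quad U:=U_0,\quad w_l:=\dim S(-Z_l)/U_lV,\quad s_l:=w_l-w_{l+1}. $$
Thus $V=U_l\oplus V_{Z_l}$ and $\dim U_l=l+2$, and some function in $U_l$ has no zeros outside
$Z_l$. For each $Q\in Z_l$, the products $a_Qa_{Q'}$ with $Q'\in Z_l\stm\{Q\}$ span a space of
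dimension $s_l$ modulo $U_lV$. Hence $s_l$ is non-increasing, and $s_l\le p/(l+1)$.

We also have
\begin{equation}\label{e:half}
  2s_l\le r+1.
\end{equation}
To see this, write $Z_1=I\stm\{Q\}$, and let $u\in U$ be a non-zero function vanishing at one of the
two remaining fixed points. Then $u$ and $a_Q$ span a space $V(-I')$ with $|I'|=k-2$. Therefore
$$ s_0+1=\dim U_1V/UV\le\dim(uV+a_QV)-k=\dim UV-k=r+2-w_0, $$
and it remains to note that $w_0\ge s_0\ge s_l$.

\begin{claim}\label{c:rel}
Let $Z=Z_l$ and $J\seq Z$.
\begin{itemize}
\item[(a)] If $|J|>s_l$, then the products $a_Qa_{Q'}$ with distinct $Q,Q'\in J$ span
$S(-Z)/U_lV$.
\item[(b)] Let $|J|\ge s_l+2l+5$ and $P\in Z\stm J$. To an identity
\begin{equation}\label{e:id}
  \textstyle\kappa+\sum_iu_iv_i=0\qquad(\kappa\in V_J^2,\ u_i\in U_l,\ v_i\in V)
\end{equation}
assign the vector $\tau_P:=\sum_iv_i(P)u_i$. Then every element of $U_l$ arises in this way.
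\end{itemize}
\end{claim}

\begin{proof}
Work modulo $U_lV$. By symmetry, any $s_l$ of the products $a_Qa_{Q'}$ with $Q$ fixed span all of them. Using this
twice, we can move both factors of any such product into $J$. This proves (a).

Let $u\in U_l$. By \eqref{e:notan} we have $ua_P\in V(-P)^2$, which proves (b) for
$J=Z\stm\{P\}$. Evaluating \eqref{e:id} on $Z$ shows that $\kappa$ involves no squares $a_Q^2$.
Fix $J_0\seq Z\stm\{P\}$ of size $s_l+1$. By (a), every identity is a linear combination of
identities, each involving only $J_0$ and at most two further points. The vectors $\tau_P$ of
some $l+2$ of these span $U_l$. This proves (b) for one set $J$ of size at most $s_l+2l+5$, and
symmetry gives the rest.
\end{proof}

Let $(M_0,T)$ be one of the pairs $(V,C)$ and $(C,V)$, so that $\la VM_0T\ra=0$. We call $T$ the
\emph{target}. Put
$$ G_T:=\{g\in R(-I)\colon gU\seq T+K^I\}, $$
where $K^I$ denotes the functions supported on $I$. If $g\in G_T$, $u\in U$, and $gu$ agrees with
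$t\in T$ outside $I$, then
\begin{equation}\label{e:res}
  \la guvm\ra=-\sum_{P\in I}t(P)v(P)m(P)\qquad(v\in V,\ m\in M_0).
\end{equation}
Let $g\in R$ agree outside $I$ with a function from $G_T$. We say that $g$ is \emph{regular} at $P\in I$ if
$\la ga_PUM_0\ra=0$; otherwise $g$ has a \emph{pole} at $P$. By \eqref{e:res}, regularity means
that $t(P)=0$ for every $u$, which amounts to at most two linear conditions.

Write $Z=Z_l$. A \emph{state of level $l$} is a triple $(M,N,G)$ of $\Sym(Z)$-invariant
subspaces with $M\seq M_0$ and $N,G\seq R(-Z)$. We require that $UM_0+U_lM\seq N$, that $G$ embed
into $G_T$ by restriction to $\Gamma\stm I$, and that for all $g\in G$ and $P\in Z$:
\begin{itemize}
\item[(i)] $\la gU_lN\ra=0$;
\item[(ii)] $\la ga_PU_lM(-P)\ra=0$;
\item[(iii)] if $g$ is regular at $P$, then $\la ga_PN\ra=0$.
\end{itemize}
Let $e\le2$ be the codimension in $G$ of the functions regular at a given point of $Z$. Let
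$G^0\seq G$ consist of the functions regular on all of $Z$. Finally, put
\begin{gather*}
  \pi:=\dim G/G^0,\qquad \mu:=|Z|-\dim M|_Z,\\
  W:=\big((VM)(-Z)+N\big)/N,\qquad w:=\dim W.
\end{gather*}
By \eqref{e:res}, the triple $\Sigma_T:=(M_0,UM_0,G_T)$ is a state of level $0$.

For $J\seq Z$, let $G(J)$ consist of the functions in $G$ that are regular on $J$. The space $V_J$
acts on
\begin{equation}\label{e:mod}
  G(J),\qquad W^*,\qquad M(-J)^*
\end{equation}
by $(a\cdot g)(y):=\la gay\ra$ and $(a\cdot\psi)(m):=\psi(am)$. The first action is well defined by
(iii). These actions commute, so Lemma~\ref{l:Pet} applies to them.

\begin{claim}\label{c:end}
Every state of level $l$ satisfies $\pi\le e(w+\mu+s_l+2l+5)$.
\end{claim}

\begin{proof}
Since $\pi\le e|Z|$, we may assume that $\mu<|Z|$ and choose $J\seq Z$ of size $s_l+2l+5$. By
symmetry, $M$ does not vanish identically at any point of $Z$. By (i) and (ii), there are
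functionals $\rho_P(g)\in U_l^*$ such that
$$ \la guvm\ra=\sum_{P\in Z}\rho_P(g)(u)\,v(P)m(P)\qquad(u\in U_l,\ v\in V,\ m\in M). $$
By (iii), $\rho_P(g)=0$ exactly when $g$ is regular at $P$. For an identity \eqref{e:id}, and for
$g\in G(J)$ and $m\in M(-J)$, we obtain
\begin{equation}\label{e:kappa}
  (\kappa\cdot g)(m)=-\sum_{P\in Z\stm J}\rho_P(g)(\tau_P)\,m(P).
\end{equation}
By Lemma~\ref{l:Pet}, $\kappa$ has rank at most $w$. The restriction of $M(-J)$ to $Z\stm J$ has
codimension at most $\mu$. Hence the map $g\mapsto(\rho_P(g)(\tau_P))_{P\in Z\stm J}$ has rank at
most $w+\mu$. By Claim~\ref{c:rel}(b), for $e$ generic identities the common kernel of these maps is
$G^0$. Since $G(J)$ has codimension at most $e|J|$ in $G$, the claim follows.
\end{proof}

We next describe two ways of passing to level $l+1$. Write $Z':=Z_{l+1}=Z\stm\{Q\}$ and $a:=a_Q$,
and set
\begin{alignat*}{2}
  G_1&:=G(\{Q\}), & M_1&:=\{m\in M(-Q)\colon am\in N\},\\
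  G_2&:=\{g\in G_1\colon a\cdot g=0\}, & \qquad h&:=\dim G_1/G_2,\quad s:=\dim M(-Q)/M_1.
\end{alignat*}
These spaces are $\Sym(Z')$-invariant, and $h,s\le w$. Consider the condition
\begin{equation}\label{e:T}
  \la G_1\,a_P\,aM_1(-P)\ra=0\quad\text{for all }P\in Z'.
\end{equation}

\begin{claim}\label{c:step}
\begin{itemize}
\item[(A)] If \eqref{e:T} holds, then $(M_1,N,G_1)$ is a state of level $l+1$, with parameters
$\mu'\le\mu+s$ and $w'\le w-h$.
\item[(B)] If $\mu+s<|Z'|$, then, after the values at $Q$ of the functions in $G_2$ are suitably
redefined, $(M,N+aM,G_2)$ is a state of level $l+1$, with $\mu'\le\mu$ and $w'=w-s$.
\end{itemize}
\end{claim}

\begin{proof}
In both cases $U_{l+1}=U_l+Ka$ and $\la G_1aN\ra=0$, and the bounds on $\mu'$ are immediate.

(A) Conditions (i) and (iii) are inherited, and (ii) follows from \eqref{e:T}. The space
$(VM_1)(-Z')=(VM_1)(-Z)$ is spanned by $U_lM_1$ and the spaces $a_PM_1(-P)$, $P\in Z$. For
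$g\in G_1$, the functional $a\cdot g$ vanishes on all of these: on the first and on $a_QM_1$
because $g$ is regular at $Q$, and on the others by \eqref{e:T}. These functionals form an
$h$-dimensional subspace of $W^*$, so $w'\le w-h$.

(B) Let $g\in G_2$. We have $\la ga^2M(-Q)\ra=0$, and $M$ does not vanish identically at $Q$. Hence there is a unique
value of $g(Q)$ for which $\la ga^2M\ra=0$. The other sums in (i)--(iii) do not involve this value.
Now (i) holds, as $\la gU_l\,aM\ra=\la ga\,U_lM\ra=0$. Condition (ii) holds since $a\cdot g=0$.

Let $g$ be regular at $P\in Z'$. The functional $m\mapsto\la ga_Pam\ra$ vanishes on $M(-P)$ by (ii),
and on $M_1$ by the old condition (iii). As $\mu+s<|Z'|$, symmetry shows that $M_1\not\seq M(-P)$.
So this functional vanishes on $M$, which proves (iii). Finally, for any $m\in M\stm M(-Q)$ we have
$(VM)(-Z')=(VM)(-Z)\oplus Kam$, whence $w'=w-s$.
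\end{proof}

\begin{claim}\label{c:gen}
Every state with $e\le1$ satisfies $\pi\le w+\mu+o(p)$.
\end{claim}

\begin{proof}
Suppose that $\pi-w-\mu$ is large. Then $\mu+s<|Z'|$, as $\pi\le|Z|$. The codimension of $G_2$ in
$G$ is at most $w+1<\pi$. So, by symmetry, for each $P\in Z'$ some function in $G_2$ has a pole at
$P$. Since $e\le1$, the space $G_1$ is then spanned by $G_2$ and by functions regular at $P$. For both kinds of
function the sums in \eqref{e:T} vanish, so \eqref{e:T} holds.

Apply step (A) if $h\ge s$, and step (B) otherwise. In step (A) the value of $\pi$ drops by at most
$1$, and in step (B) by at most $h+1$. Either way, $\pi-w-\mu$ drops by at most $1$. We can therefore
reach any given level $l$ with $\pi-w-\mu$ changed downwards by at most $l$. Since
$s_l\le p/(l+1)$, this contradicts Claim~\ref{c:end} when $l$ is big enough.
\end{proof}

We now examine the two initial states. The space $UM_0$ lies in $T^\perp(-I)$, which has dimension
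$\dim M_0+r+2$. Define $w_V,w_C\ge0$ by
$$ \dim UM_0=\dim M_0+r+2-w_{M_0}. $$
Thus $w_V=w_0$, and $\Sigma_T$ has $w\le w_{M_0}$. Let $u_0,u_1$ be a basis of $U$. These two functions
have no common zero outside $I$. So $G_T$ is isomorphic to the space of relations $u_0t_1=u_1t_0$ with
$t_0,t_1\in T$, by the rule $t_i=gu_i$ outside $I$. Consequently,
\begin{equation}\label{e:dimG}
  \dim G_T=2\dim T-\dim UT=\dim T-r-2+w_T.
\end{equation}
The subspace $G^0$ embeds into $T(-I)$. Writing $\pi_T$ for the value of $\pi$ in $\Sigma_T$, we get
\begin{equation}\label{e:pi}
  \pi_V\ge k-r+w_V-4,\qquad \pi_C\ge\min\{k,\gamma\}-r+w_C-4.
\end{equation}

If one of the two initial states has $\pi>0$, then the other has $e\le1$. Indeed, we then have a relation
$u_0m_1=u_1m_0$ with $m_0,m_1\in M_0$ not both zero at $P$. Substituting it into \eqref{e:res} with
$v=a_P$ gives a non-trivial linear equation for the pairs $(t_0(P),t_1(P))$.

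Suppose that $\min\{k,\gamma\}-r$ is large. Then both states have $e\le1$. In $\Sigma_C$ we have $\mu=0$, and in
$\Sigma_V$ we have $\mu\le k-\min\{k,\gamma\}$. So Claim~\ref{c:gen} and \eqref{e:pi} give
$$ \min\{k,\gamma\}-r\le w_V-w_C+o(p),\qquad \min\{k,\gamma\}-r\le w_C-w_V+o(p), $$
which is absurd. As $\gamma-r\ge\eps p$, we conclude that
\begin{equation}\label{e:crit}
  r=k+o(p),\qquad\text{and}\qquad x:=\gamma-k\ \text{ is large}.
\end{equation}

In this situation $\Sigma_V$ has $e\le1$. Indeed, for two relations $(t_0,t_1)$ and $(t_0',t_1')$ in
$V$, the function $t_0t_1'-t_1t_0'\in S$ is supported on $I$, and so is zero because $\gamma>|I|$. Thus
$w_V\le w_C+o(p)$ by Claim~\ref{c:gen}, and $\dim G_C\ge x+w_0-o(p)$ by \eqref{e:dimG}.

Call a state of level $l$ \emph{good} if its target is $C$, it has the form $(V,U_lV,G)$, and
$$ \dim G\ge x+w_l-o(p). $$
We have just seen that $\Sigma_C$ is good. In a good state $\mu=0$ and $w=w_l$. Moreover
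$G^0U_l\seq C(-Z)$, so $\dim G^0\le x+l+2$ and $\pi\ge w_l-o(p)$.

\begin{claim}\label{c:good}
If a good state of level $l$ exists and $w_l$ is large, then this state has $e\le1$, and there is a good
state of level $l+1$.
\end{claim}

\begin{proof}
Since $w_V\ge w_l$ is large, $\pi_V>0$ by \eqref{e:pi}, and hence $e\le1$. We have $s=s_l$, so step (B)
is available by \eqref{e:half}. It lowers $\dim G$ by at most $h+1$, and it suffices to show that
$h\le s+o(p)$. If $w_{l+1}=o(p)$, this follows from $h\le w_l$.

Otherwise $\pi\ge s+3$, and we verify \eqref{e:T}. Let $P\in Z'$, and let $H\seq Z'\stm\{P\}$ have size
$s+1$. By symmetry there exist $m'\in M_1\cap(a_P+V_H)$ and a function $g\in G_1$ that is regular on $H$ and has a pole at
$P$. For $m\in M_1\cap V_H$, both $am$ and $am'$ lie in $N$, so (iii) gives
$$ \la ga_P\,am\ra=\la gm'\,am\ra=\la gm\,am'\ra=0. $$
As $e\le1$, the left side vanishes for all $g\in G_1$. When $H$ varies, these functions $m$ span
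$M_1(-P)$ modulo $U_l$. For $m\in U_l$ the sum vanishes by (ii). Thus \eqref{e:T} holds, and
Claim~\ref{c:gen}, applied after step (A), gives
$$ w_l-o(p)\le\pi-1\le(w_l-h)+s+o(p). \qedhere $$
\end{proof}

\begin{claim}\label{c:Pl}
In a good state, let $J\seq Z$ have size $j>s_l$, and put $Y:=Z\stm J$. Let $X\seq G^0$ satisfy
$\dim X\ge x-\xi$, and suppose that the subspaces $V_J\cdot X$ and $V_J\cdot V_J\cdot X$ of the spaces
\eqref{e:mod} have dimension at most $\beta$. If $\Delta:=j+\xi+2\beta+l+2\le\dim X$, then
$$ \dim V(-Y)^2\le(2+\Delta/\dim X)\Delta+1. $$
\end{claim}

\begin{proof}
Put $E:=V(-Y)=U_l+V_J$. We first bound the pointwise product $EX\seq R(-Z)$. Its image in $S(-Z)^*$ has
dimension at most $\beta$. A function $f\in EX$ in the kernel agrees outside $Z$ with some $c\in C$.

Let $M'\seq V(-J)$ be the annihilator of $V_J\cdot V_J\cdot X$. For $g\in X$ and $m\in M'$, the functional
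$y\mapsto\la gmy\ra$ vanishes on $U_lV$ and on $V_J^2$. By Claim~\ref{c:rel}(a) it vanishes on $S(-Z)$.
Hence $\la fma_P\ra=0$ for all $P\in Y$, because $Ea_P\seq S(-Z)$. Comparing this with $\la cma_P\ra=0$, we
get $c(P)m(P)=0$. The space $M'$ has at most $\beta$ common zeros on $Y$, so $c$ lies in a fixed space of
dimension at most $\gamma-|Y|+\beta$. Altogether,
$$ \dim EX\le\gamma-|Y|+2\beta\le\dim X+\Delta. $$

Let $X'\seq X$ be a non-zero subspace minimizing the ratio $\theta:=\dim EX'/\dim X'$. Then
$\theta\le1+\Delta/\dim X$, and $\dim E^2X'\le\theta^2\dim X'$ by Lemma~\ref{l:Pet}. It remains to show
that
$$ \dim E^2X'\ge\dim E^2+\dim X'-1. $$
Choose $u\in U_l$ with no zeros outside $Z$. Since $uX'\seq C$, the support of $X'$ has at least
$\dim S+\dim X'$ points. Choose $\dim X'$ of them on which $X'$ restricts injectively, and a set $H$ of
$\dim E^2-1$ others. By symmetry, $E^2$ maps onto $K^H$ and contains a function $q$ whose zero set
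outside $Y$ is exactly $H$. So the restriction $E^2X'\to K^H$ is surjective, and its kernel contains $qX'$, which has
dimension $\dim X'$.
\end{proof}

\begin{claim}\label{c:small}
For every $\zeta>0$ there is a good state with $w_l\le\zeta p$.
\end{claim}

\begin{proof}
By Claim~\ref{c:good} we may assume that all the $w_l$ are large, and that there are good states with
$e=1$ at all levels. Fix $\theta\in(1/2,1)$ and $l$, and take $J\seq Z$ of size $j=s_l+2l+5=O(p/l)$. For a
generic identity \eqref{e:id}, the kernel of $\kappa$ on $G(J)$ is $G^0$, by \eqref{e:kappa}. So $\kappa$
has rank at least $\pi-j\ge w_l-j-o(p)$.

Apply Lemma~\ref{l:Pet} to the spaces \eqref{e:mod}. It gives $X_1\seq G(J)$ of codimension at most
$w_l/\theta$, such that $V_J\cdot X_1$ and $V_J\cdot V_J\cdot X_1$ have dimension at most
$\beta:=(j+o(p))/(1-\theta)$. The space $X:=X_1\cap G^0$ is the kernel of $\kappa$ on $X_1$, so
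$$ \dim X\ge\dim G-j-w_l/\theta-\beta\ge x-(1/\theta-1)w_l-j-\beta-o(p). $$
Choosing first $\theta$ close to $1$ and then $l$ big, we make $\Delta/p$ in Claim~\ref{c:Pl} as small as
we please. By that claim and Claim~\ref{c:rel}(a), $w_l\le\dim V(-Y)^2\le3\Delta+1$.
\end{proof}

We can now finish the proof of the Proposition. Fix $\alpha>0$, small compared with the limits of $x/p$
and $k/p$, and then fix $\zeta$ much smaller than $\alpha$. Take the state given by Claim~\ref{c:small}. As
$s_l\le w_l$, Claim~\ref{c:end} shows that $\dim G^0\ge x-O(\zeta p)$.

Let $J\seq Z$ have size $j=\lfloor\alpha p\rfloor$, and apply Lemma~\ref{l:Pet} with $\theta=1$ to the spaces
$G^0$, $W^*$, $V(-J)^*$. It provides a space $X$ as in Claim~\ref{c:Pl}, with $\xi,\beta=O(\zeta p)$.
Therefore $E=V(-Y)$, which has dimension $n=j+l+2$, satisfies $\dim E^2\le2.5n$.

Let $b_1,\dots,b_k$ be the basis of $V$ dual to the $k$ fixed points, ordered so that $b_1,\dots,b_n$ span
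$E$. Let $q(i)$ be the dimension of the square of the span of $b_1,\dots,b_i$. Since $q(n)<3n-4$, we have
$q(i)-q(i-1)\le2$ for some $3\le i\le n$. The squares $b_i^2$ are independent modulo the mixed products.
So any two of the products $b_ib_{i'}$ with $i'<i$ are dependent modulo the products of
$b_1,\dots,b_{i-1}$. By symmetry, the same holds with any larger index in place of $i$. Thus all later
increments of $q$ are at most $2$, and
$$ r=q(k)-2k\le q(n)-2n\le n/2. $$
This contradicts \eqref{e:crit} and proves the Proposition. \qed

\section{Proof of Theorem \ref{t:main}}

Suppose that the theorem fails for some $\eps$. Then there is a sequence of counterexamples with
$p\to\infty$ and $r\le k+o(k)$. By Lemma~\ref{l:GR}, it satisfies \eqref{e:hyp}. We first find structure in
almost all of $A$, while retaining a few prescribed elements.

\begin{claim}\label{c:F}
Let $F\seq A$. Suppose that either $|F|=1$, or $|F|=O(1)$ and $A$ is almost a bi-progression. Then there is
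a set $X$ of type I or II with $F\seq X\seq A$ and $|X|=k-o(p)$.
\end{claim}

\begin{proof}
Take $y,A',D$ from Lemma~\ref{l:smooth}. After a dilation and a translation, we may assume that $y=1$ and
identify $A$ with a subset of $[0,p-2]\seq\Z$. Put
$$ X:=A'\cup F,\qquad \bar X:=X\cup(A'+1),\qquad u:=|(A'+1)\stm A'|. $$
In this proof, sums of these sets are taken in $\Z$ unless stated otherwise.

Let $\Gamma$ be the set of roots of $t^p-zt-1$ over $\mathbb C(z)$, and let $K$ be the splitting field. The
map $t\mapsto(t^p-1)/t$ has degree $p$. Its critical points in $\mathbb C^*$, given by $(1-p)t^p=1$, are simple and
have distinct images. So the Galois group is transitive and contains a transposition. Having prime degree,
it equals $\Sym(\Gamma)$.

Let $V\seq K^\Gamma$ be spanned by the functions $t^a$, $a\in\bar X$. This space is invariant and has dimension
$\bar k=k+u-o(p)$. Modulo $p$, all but $o(p)$ sums of two elements of $A'\cup(A'+1)$ lie in $D$. Hence $\bar k<p/2$ by
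the Cauchy--Davenport inequality.

On $\Gamma$ we have $t^{\sigma+p}=t^\sigma+zt^{\sigma+1}$. So the functions $t^\sigma$, where
$\sigma\in2\bar X$ has its residue in $D$, span a space of dimension at most $|D|+o(p)$. If $|F|=1$, then
at most $|2A\bmod p|-|D|+u+o(p)$ other sums $\sigma$ remain. In the second case of the claim $u=o(p)$, and we
may enlarge $D$ to contain $F+A$ modulo $p$, after which only $o(p)$ sums remain. Either way,
$$ \dim V^2\le2k+r+u+o(p)=2\bar k+(r-u)+o(p). $$
The Proposition therefore applies, with $\eps/2$ in place of $\eps$.

Fix a root $t\in\Gamma$. We obtain a functional $L$ on $V^2$ that vanishes on $V(-t)^2$ and is not a multiple
of evaluation at $t$. Take $v_0\in V$ with $v_0(t)=1$, and put
$\partial(v):=L(vv_0)-v(t)L(v_0^2)/2$. Then
$$ L(vv')=\partial(v)v'(t)+v(t)\partial(v')\qquad(v,v'\in V). $$
Write the value of $\partial$ on the monomial of degree $a$ as $\omega(a)t^a$, and the value of $L$ on the monomial of
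degree $\sigma$ as $\Omega(\sigma)t^\sigma$. Then $\omega$ is non-constant on $\bar X$, and
$\Omega(a+b)=\omega(a)+\omega(b)$.

It follows that $\omega(a+1)-\omega(a)$ has the same value $\lambda$ for all $a\in A'$. Hence
$\Omega(\sigma+1)=\Omega(\sigma)+\lambda$ for $\sigma\in A'+\bar X$. If also $\sigma+p\in2\bar X$, then
the trinomial relation gives
$$ \Omega(\sigma+p)=\Omega(\sigma)+\lambda(1-t^{-p}). $$
Put $\omega'(a):=\omega(a)-\lambda(1-t^{-p})a/p$. For $a\in A'$ and $b\in\bar X$, the sum
$\omega'(a)+\omega'(b)$ then depends only on $a+b$ modulo $p$.

Suppose that $\omega'$ is constant on $X$. Since $2A'$ contains two consecutive residues, we get
$\omega'(a+1)=\omega'(a)$ for $a\in A'$; that is, $\lambda=\lambda(1-t^{-p})/p$. As $t$ is transcendental,
$\lambda=0$, and so $\omega$ is constant on $\bar X$, a contradiction.

Composing $\omega'$ with a suitable $\mathbb Q$-linear functional on $K$, we obtain a non-constant map
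$X\to\Z$. Its graph in $\Zp\times\Z$ has at most $2k+r+|F|^2$ sums, and Lemma~\ref{l:graph} applies.
\end{proof}

We distinguish two cases.

\subsection*{Case I: $A$ is almost a bi-progression}
Suppose that a subset of $A$ of size $k-o(p)$ has type I or II, with difference $d$. Up to $o(p)$ elements,
$d^{-1}\ast A$ is then either a subset of an interval shorter than $p/2$, or a union of two intervals. In both
cases $p=O(|\widehat A(j/d)|)$ for some integer $1\le j\le O(1)$. By Parseval's identity, this confines $d$ to a
set of bounded size.

Choose $F\seq A$ of bounded size so that, for each such $d$, every element of $d^{-1}\ast A$ is within
$\eps p/100$ of an element of $d^{-1}\ast F$. Apply Claim~\ref{c:F}, and dilate so that the difference is $1$.

If $X$ has type I, then $A$ lies in an interval of length $k+r+\eps p/50+o(p)<p/2$. If $X$ has type II, then
$k\le(1-\eps)p/4+o(p)$, so $A\seq I_1\cup I_2$ for two intervals with $|I_1|+|I_2|<p/4$. We may assume that
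both of them meet $A$. Unless (b) holds, two of the sets $2I_1$, $I_1+I_2$, $2I_2$ intersect. If $I_1+I_2$ is
one of these two, then $A$ lies in an interval shorter than $p/2$. Otherwise the same is true of
$2\ast A\seq2I_1\cup2I_2$. So $A$ is not a counterexample.

\subsection*{Case II: no subsequence of the sets $A$ is almost a bi-progression}
By Claim~\ref{c:F}, each $a\in A$ lies in a progression $I_a$ that has at most $\ell=k+r+o(p)<p/2$ terms and
contains all but $o(p)$ elements of $A$. These estimates are uniform in $a$, since $a$ may depend on $p$.

All the $I_a$ have the same difference, up to sign. Indeed, the positions of an element in $I_a$ and in $I_{a'}$
embed $A\cap I_a\cap I_{a'}$ into $\Z^2$ as a Freiman isomorphic copy. By Lemma~\ref{l:Z}, this copy has type I,
so it lies on a line. If a coordinate of the primitive direction of this line had absolute value at least $2$,
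then almost all of $A$ would lie in a progression with $\ell/2+1\le k+o(p)$ terms, which is excluded. We may thus
assume that all the $I_a$ are intervals.

Take one of them, and discard sufficiently many, but $o(p)$, elements of $A$ at each of its ends. We obtain an
interval contained in every $I_a$ and containing $k-o(p)$ elements of $A$. After a translation, this interval is
$[0,L]$. Lift each $I_a$ to an interval of integers containing $[0,L]$. This lifts $A$ to a set
$B\seq[L-\ell,\ell]$.

Let $B_0:=B\cap[0,L]$. The set $B+B_0\seq[L-\ell,L+\ell]$ injects into $\Zp$, so
$B_1:=B_0\cup\{\min B,\max B\}$ satisfies $|2B_1|\le|2A|+3$. By Lemma~\ref{l:Z}, $B_1$ has type I, and as
above the difference of the progression is $1$. Hence
$$ \max B-\min B\le k+r+o(p)<p/2. $$
Thus (a) holds, and this contradiction completes the proof. \qed

\section{Proofs of Theorem \ref{t:3k} and the Corollary}

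In case (b) of Theorem~\ref{t:main}, the Cauchy--Davenport inequality gives $|2A|\ge3k-3$. Under the hypotheses of
Theorem~\ref{t:3k} we are therefore in case (a). Then $A$ is the image, under an affine map, of a set of integers
with the same number of sums, and Lemma~\ref{l:Z}(a) applies. The last assertion of the theorem holds because
$r\le k-4$.

Now let $A$ be sum-free, with $n=|A|\ge(1/4+\eps)p$. Both $2A$ and $A-A$ are disjoint from $A$, so each has at
most $p-n\le3n-4$ elements. In particular $r\le p-3n$, and $2n+2r\le(1-4\eps)p$. By Theorem~\ref{t:main}, some
dilate of $A$ is a translate of the image of a set $B\seq[0,(p-1)/2]$ with $\gcd(B-B)=1$.

We have $|B-B|=|A-A|\le3n-4$, so by Lemma~\ref{l:Z}(a) the set $B-B$ contains $2n-1$ consecutive integers. This
interval meets its negative, since $2(2n-1)>3n-4$. Hence $B-B\supseteq[-(n-1),n-1]$. The dilate is sum-free, so it avoids this
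interval modulo $p$; that is, it lies in $[n,p-n]$. \qed

\begin{thebibliography}{ACGH85}

\bibitem[ACGH85]{ACGH} {\sc E.~Arbarello, M.~Cornalba, P.~Griffiths}, and {\sc J.~Harris},
\emph{Geometry of algebraic curves}, Vol.~I, Springer, 1985.

\bibitem[CGG19]{CGG} {\sc P.~Candela, D.~Gonz\'alez-S\'anchez}, and {\sc D.J.~Grynkiewicz},
On sets with small sumset and $m$-sum-free sets in $\Zp$, arXiv:1909.07967.

\bibitem[CSS20]{CSS} {\sc P.~Candela, O.~Serra}, and {\sc C.~Spiegel},
A step beyond Freiman's theorem for set addition modulo a prime,
\emph{J. Th\'eor. Nombres Bordeaux} {\bf 32} (2020), 275--289.

\bibitem[CTZ26]{CTZ} {\sc A.~Couvreur, N.~Tanisali}, and {\sc G.~Z\'emor},
Inverse theorems for MDS codes with small Schur squares, arXiv:2612.22790.

\bibitem[DL08]{DL} {\sc J.-M.~Deshouillers} and {\sc V.F.~Lev},
A refined bound for sum-free sets in groups of prime order,
\emph{Bull. London Math. Soc.} {\bf 40} (2008), 863--875.

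\bibitem[EGH93]{EGH} {\sc D.~Eisenbud, M.~Green}, and {\sc J.~Harris},
Higher Castelnuovo theory, \emph{Ast\'erisque} {\bf 218} (1993), 187--202.

\bibitem[Gr05]{Gr} {\sc B.~Green},
A Szemer\'edi-type regularity lemma in abelian groups, with applications,
\emph{Geom. Funct. Anal.} {\bf 15} (2005), 340--376.

\bibitem[GR06]{GR06} {\sc B.~Green} and {\sc I.Z.~Ruzsa},
Sets with small sumset and rectification,
\emph{Bull. London Math. Soc.} {\bf 38} (2006), 43--52.

\bibitem[GR07]{GR07} \bysame, Freiman's theorem in an arbitrary abelian group,
\emph{J. London Math. Soc.} {\bf 75} (2007), 163--175.

\bibitem[G13]{G13} {\sc D.J.~Grynkiewicz}, \emph{Structural additive theory}, Springer, 2013.

\bibitem[G24]{G24} \bysame, The $3k-4$ theorem modulo a prime: high density for $A+B$,
arXiv:2402.15028.

\bibitem[J07]{J} {\sc R.~Jin},
Characterizing the structure of $A$ when the ratio $|2A|/|A|$ is bounded by $3+\epsilon$,
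\emph{Adv. Math.} {\bf 216} (2007), 711--752.

\bibitem[LS23]{LS} {\sc V.F.~Lev} and {\sc O.~Serra},
Towards $3n-4$ in groups of prime order,
\emph{Electron. J. Combin.} {\bf 30} (2) (2023), P2.48.

\bibitem[Pk08]{Pk} {\sc I.~Petrakiev},
A step in Castelnuovo theory via Gr\"obner bases,
\emph{J. Reine Angew. Math.} {\bf 619} (2008), 49--73.

\bibitem[Pt12]{Pt} {\sc G.~Petridis},
New proofs of Pl\"unnecke-type estimates for product sets in groups,
\emph{Combinatorica} {\bf 32} (2012), 721--733.

\bibitem[SZ09]{SZ} {\sc O.~Serra} and {\sc G.~Z\'emor},
Large sets with small doubling modulo $p$ are well covered by an arithmetic progression,
\emph{Ann. Inst. Fourier} {\bf 59} (2009), 2043--2060.

\bibitem[TV08]{TV} {\sc T.~Tao} and {\sc V.~Vu},
John-type theorems for generalized arithmetic progressions and iterated sumsets,
\emph{Adv. Math.} {\bf 219} (2008), 428--449.

\end{thebibliography}
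\end{document}
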